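\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exam}[theo]{Example}
\newcommand{\rb}{\overline{r}}
\newcommand{\hn}{\mathfrak{h}(n)}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wo}[1]{\langle #1\rangle}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\tr}{tr}

\title{A Finite Presentation of Skein Algebras\\ on the Humphries Generators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

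\begin{abstract}
We give an explicit finite presentation of the Kauffman bracket skein algebra, over $\mathbb{Q}(A)$, of a surface of genus $g\geq2$ with at most two boundary components. With at most one boundary component, the generators are the $2g+1$ Humphries curves. Besides the $q$-Serre relations of their intersection graph, four relations suffice in every genus, together with a fifth one if the surface is closed. This provides the presentation sought by Santharoubane, whose conjectural list of relations is known to be incomplete. The proof transports a few small relations by braid group automorphisms and $q$-commutators, and compares the result with the invariant theory of ${\rm SO}_4$. The same method shows that the kernel of the map from the Nelson--Regge algebra $U'_q(\mathfrak{so}_n)$ to the skein algebra is generated by one central element of $U'_q(\mathfrak{so}_5)$.
\end{abstract}

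\section{Introduction}

The Kauffman bracket skein algebra of the one-holed torus has three generators, each of which is a $q$-commutator of the other two. This was found by Bullock and Przytycki~\cite{BP}, who also treated the two-holed torus and the four-holed sphere, where the Askey--Wilson relations appear. They asked for the structure of the skein algebra of an arbitrary surface \cite[Problem~1.92(J)]{Kir}. Presentations have since been obtained for planar surfaces~\cite{Ch1,CL} and in genus two~\cite{Art,Ch3,CS}; see also~\cite{G2} for the deformed genus two algebra. In general, Chen~\cite{Ch2} attached generators to a cutting graph of the surface, and proved that the ideal of relations is generated in degree at most six by relations supported on small subsurfaces.

The mapping class group suggests a much shorter answer. It is generated by the Dehn twists along the $2g+1$ Humphries curves, and Wajnryb~\cite{Waj} showed that only three relations have to be added to the braid and commutation relations. Santharoubane~\cite{San} proved that the same curves generate the skein algebra over $\mathbb{Q}(A)$. He conjectured that a presentation is obtained by requiring the twists, written as $q$-commutators, to satisfy the relations of the mapping class group. Guu~\cite{Guu} has recently disproved this conjecture, and observes that no compact presentation by a small family of curves was known in general.

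We obtain such a presentation here. Definition~\ref{def:h} adds four relations to the $q$-Serre relations of the Humphries graph. They do not depend on the genus and involve at most seven generators. Our main result, Theorem~\ref{th:main}, identifies this algebra with the skein algebra of a surface with one or two boundary components. One more relation gives the closed surface (Theorem~\ref{th:closed}).

The guiding idea is taken from the work of Cramp\'e, Frappat, Poulain d'Andecy and Ragoucy on the higher-rank Askey--Wilson algebra~\cite{CFPR}. They impose relations in the smallest cases only, and produce the others by two kinds of maps: braid group automorphisms, which move an index by a $q$-commutator, and coproduct maps, which split an index. Our Lemma~\ref{lem:move} is the counterpart of their formulas for moving an index. The role of the coproduct is played by Lemma~\ref{lem:transport}, which extracts a polarisation operator from a $q$-commutator. It allows us to treat the relations as a $\mathfrak{gl}_n$-module, although $\mathfrak{gl}_n$ does not act on the algebra. Only highest weight relations then need to be imposed, and Weyl's second fundamental theorem tells us which ones. The description of character varieties by vectors in dimension four goes back to Nelson and Regge~\cite{NR}, see also~\cite{FW}. Comparison with classical invariant theory is also used in~\cite{Ch2,CL}.

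As a second application, we determine the relations satisfied by a chain of curves. These curves generate the quotient of $U'_q(\mathfrak{so}_n)$ studied in three-dimensional gravity~\cite{CF,NR}, and the kernel turns out to be generated by a single element (Theorem~\ref{th:NR}). All our results are over $\mathbb{Q}(A)$. We do not treat integral forms or roots of unity, and we do not claim that our list of relations is minimal.

\medskip\noindent{\bf Organisation.} The algebra $\hn$ is defined in Section~\ref{sec:def} and mapped to the skein algebra in Section~\ref{sec:skein}. Its classical limit is set up in Section~\ref{sec:limit}, and the main theorem is proved in Section~\ref{sec:transport}. Section~\ref{sec:cons} contains the applications. The skein computations are collected in Appendix~\ref{app}.

\section{The algebra $\hn$}\label{sec:def}

We work over $\Bbbk=\mathbb{Q}(A)$, fix $n\geq5$, and set
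\[
q=A^2,\qquad \hbar=q-q^{-1},\qquad \kappa=q+q^{-1},\qquad [a,b]_A=\hbar^{-1}\big(Aab-A^{-1}ba\big).
\]
The ordinary commutator is $[a,b]$. Note the identity $[[a,b]_A,a]_A=[a,[b,a]_A]_A$.

\subsection{Braid group automorphisms}

The \emph{Humphries graph} is the path $1,2,\dots,n-1$ with an extra vertex $0$ joined to $4$. Let $\cB_n$ be the algebra generated by $x_0,\dots,x_{n-1}$ with the $q$-Serre relations
\begin{equation}\label{eq:serre}
[[x_i,x_j]_A,x_i]_A=x_j\quad\text{if $i$, $j$ are adjacent},\qquad [x_i,x_j]=0\quad\text{otherwise}.
\end{equation}
Omitting $x_0$ gives the algebra $U_n=U'_q(\mathfrak{so}_n)$ of~\cite{GK}, up to rescaling the generators by $\hbar$.

For $1\leq j<n$, there are mutually inverse automorphisms $r_j$, $\rb_j$ of $\cB_n$ with
\[
r_j(x_i)=[x_j,x_i]_A,\qquad \rb_j(x_i)=[x_i,x_j]_A\qquad\text{if $i$ is adjacent to $j$},
\]
and fixing the other generators. They satisfy the braid relations. This is known for $U_n$~\cite{KP,MR}, and it carries over because each identity to be checked involves at most three vertices of a tree.

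For a permutation $w$ of $\{1,\dots,n\}$, let $\rb_w$ be the product of the $\rb_j$ along a reduced word. We have $\rb_i\rb_j(x_i)=x_j$ for $|i-j|=1$, $i,j\geq1$. The usual induction on the length (as in \cite[Proposition~8.20]{Jan}) gives
\begin{equation}\label{eq:simple}
\rb_w(x_i)=x_j\qquad\text{whenever }w(i)=j,\ w(i+1)=j+1.
\end{equation}

Let $(m,u)$ be $(2,x_1)$ or $(4,x_0)$. Then $u$ is fixed by $\rb_j$ for $j\neq m$, so $\rb_w(u)$ depends only on the subset $I=w(\{1,\dots,m\})$. We call it $u_I$, and we write $x_I$ if $m=2$ and $d_I$ if $m=4$. Subsets are listed in increasing order, without braces. For example, $x_{j,j+1}=x_j$, $x_{13}=[x_1,x_2]_A$, $d_{1234}=x_0$ and $d_{1235}=[x_0,x_4]_A$.

\begin{lemm}\label{lem:move}
Let $|I|\in\{2,4\}$ and $1\leq j<n$.
\begin{enumerate}
\item If $I$ contains both or neither of $j$, $j+1$, then $[x_j,u_I]=0$ and $r_j(u_I)=u_I$.
\item If $j\in I$ and $j+1\notin I$, let $I^+$ be obtained by replacing $j$ with $j+1$. Then
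\begin{gather}
x_ju_I-q\,u_Ix_j=-A\hbar\,u_{I^+},\qquad x_ju_{I^+}-q^{-1}u_{I^+}x_j=A^{-1}\hbar\,u_I,\label{eq:move}\\
r_j(u_{I^+})=u_I,\qquad r_j(u_I)=A^{-1}x_ju_I-q^{-1}u_{I^+}.\label{eq:rmove}
\end{gather}
\end{enumerate}
\end{lemm}

\begin{proof}
Choose $w$ and $i$ with $w(\{1,\dots,m\})=I$, $w(i)=j$ and $w(i+1)=j+1$. We have $i\neq m$ in the first case and $i=m$ in the second. Moreover $\rb_w\rb_i=\rb_j\rb_w$, and $\rb_w(x_i)=x_j$ by~\eqref{eq:simple}. The first item is the image by $\rb_w$ of the same statement for $u$ and $x_i$.

In the second case we get $u_{I^+}=\rb_j(u_I)=[u_I,x_j]_A$, and~\eqref{eq:serre} gives $[x_j,u_{I^+}]_A=u_I$. These are the relations~\eqref{eq:move}. Applying $r_j$ to the last equality gives $r_j(u_I)=[x_j,u_I]_A$, which we reorder with~\eqref{eq:move}.
\end{proof}

\begin{lemm}\label{lem:chords}
For $i<j<k<l$, we have
\begin{gather*}
[x_{ij},x_{jk}]_A=x_{ik},\qquad [x_{jk},x_{ik}]_A=x_{ij},\qquad [x_{ik},x_{ij}]_A=x_{jk},\\
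[x_{ij},x_{kl}]=[x_{il},x_{jk}]=0,\qquad [x_{ik},x_{jl}]=\hbar\,(x_{il}x_{jk}-x_{ij}x_{kl}).
\end{gather*}
\end{lemm}

\begin{proof}
These are the standard relations of $U_n$. Applying $\rb_w$ with $w$ increasing on $\{1,2,3,4\}$, we reduce to the indices $1,2,3,4$. All but the last relation are then cases of Lemma~\ref{lem:move}. For the last one, write $x_{24}=[x_{23},x_{34}]_A$ and move $x_{13}$ to the right with~\eqref{eq:move}.
\end{proof}

\subsection{Definition}

For $i<j<k<l$, we put
\begin{gather*}
P_{ijkl}=x_{ik}x_{jl}-q^{-1}x_{ij}x_{kl}-q\,x_{il}x_{jk},\qquad d'_{ijkl}=P_{ijkl}-d_{ijkl},\\
s_{ijk}=A\,x_{ij}x_{jk}x_{ik}-q\,x_{ij}^2-q^{-1}x_{jk}^2-q\,x_{ik}^2+\kappa,
\end{gather*}
and for $I=\{i_1<\dots<i_6\}$,
\[
W_I=-\kappa^{-1}\sum_{t=2}^{6}(-q)^{t-4}\,x_{i_1i_t}\,P_{I\setminus\{i_1,i_t\}}.
\]

\begin{defi}\label{def:h}
The algebra $\hn$ is the quotient of $\cB_n$ by the relations
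\begin{gather}
r_1r_2r_3r_4(x_0)=d'_{2345},\tag{R1}\label{R1}\\
d_{1234}\,d'_{1234}=x_{34}\,[x_{23},[x_{12},x_{14}]_A]_A-q\,s_{123}-q^{-1}s_{124}-x_{12}^2,\tag{R2}\label{R2}\\
\begin{aligned}
d'_{1256}\,d_{1234}+d_{1256}\,d'_{1234}={}&\hbar^{-1}\big(qP_{1256}P_{1234}-q^{-1}P_{1234}P_{1256}\big)\\
&-\kappa P_{3456}-2x_{34}x_{56}-x_{12}W_{123456},
\end{aligned}\tag{R3}\label{R3}\\
[d'_{1567},d_{1234}]_A+[d_{1567},d'_{1234}]_A=W_{234567}.\tag{R4}\label{R4}
\end{gather}
A relation containing an index greater than $n$ is omitted.
\end{defi}

\begin{exam}
For $n=5$ the Humphries graph is a path with five vertices, so $\mathfrak{h}(5)$ is the quotient of $U'_q(\mathfrak{so}_6)$ by~\eqref{R1} and~\eqref{R2}.
\end{exam}

\section{Connection with the skein algebra}\label{sec:skein}

We write $\cS(\Sigma)$ for the Kauffman bracket skein algebra of an oriented surface $\Sigma$ over $\Bbbk$. The first factor of a product lies on top, and a trivial circle equals $-\kappa$. The multicurves without trivial component form a basis.

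Let $\Sigma_n$ be the double cover of a disc branched over $n$ points placed on a circle. It has genus $g$, with one boundary component if $n=2g+1$ and two if $n=2g+2$. The radial segment from the $i$th point to the boundary lifts to an arc $\beta_i$. These arcs cut $\Sigma_n$ into two discs, exchanged by the deck involution $\iota$. They appear in the same cyclic order around both discs, while the order of the points on a given arc is reversed from one disc to the other.

A link diagram is thus a pair of systems of chords. We number the points in the direction for which a chord $(ac)$ passing over a chord $(be)$, with $a,b,c,e$ in cyclic order, resolves as
\begin{equation}\label{eq:cross}
A^{-1}(ab)(ce)+A\,(ae)(bc).
\end{equation}
We denote by $\wo{i_1i_2\dots i_{2m}}$ the curve which goes from $\beta_{i_1}$ to $\beta_{i_2}$ in the first disc, from $\beta_{i_2}$ to $\beta_{i_3}$ in the second, and so on. Its image by $\iota$ is $\wo{i_1i_2\dots i_{2m}}'$, and two equal adjacent letters cancel. For $n=2g+1$, the curves $\wo{1234},\wo{12},\wo{23},\dots,\wo{n-1,n}$ are the Humphries curves.

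\begin{prop}\label{prop:pi}
The assignment $x_0\mapsto\wo{1234}$, $x_j\mapsto\wo{j,j+1}$ defines a morphism $\pi\colon\hn\to\cS(\Sigma_n)$. It satisfies
\[
\pi(u_I)=\wo{I},\qquad \pi(d'_I)=\wo{I}',\qquad \pi(W_I)=\wo{I}+\wo{I}',\qquad \pi(s_{ijk})=\wo{ijkijk}.
\]
\end{prop}

\begin{proof}
If two curves $\gamma$, $\gamma'$ meet once, then $[\gamma,\gamma']_A$ is the smoothing of $\gamma\gamma'$ with coefficient $A$, which is the Dehn twist of $\gamma'$ along $\gamma$. Hence~\eqref{eq:serre} holds, and on $\cB_n$ we have $\pi r_j=t_j\pi$, where $t_j$ is the twist along $\pi(x_j)$, as in~\cite{San}. This twist lifts a half twist of the disc. It acts on words by Artin's substitution
\begin{equation}\label{eq:artin}
t_j\colon\quad j\mapsto j,\,j+1,\,j,\qquad j+1\mapsto j,
\end{equation}
the direction being fixed by the equality $[\wo{12},\wo{23}]_A=\wo{13}$, which follows from~\eqref{eq:cross}. This gives $\pi(u_I)=\wo{I}$. The formula for $s_{ijk}$ is that of~\cite{BP} for the boundary of a one-holed torus. The two other formulas and the relations \eqref{R1}--\eqref{R4} are checked in Appendix~\ref{app}.
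\end{proof}

\begin{theo}\label{th:main}
For all $n\geq5$, the map $\pi\colon\hn\to\cS(\Sigma_n)$ is an isomorphism.
\end{theo}

\section{Limit to the invariants of ${\rm SO}_4$}\label{sec:limit}

\subsection{The classical algebra}

Let $R$ be the ring of polynomial functions over $\mathbb{Q}$ of $n$ matrices $g_1,\dots,g_n$ of size two which are invariant under left and right multiplication by ${\rm SL}_2$. It is graded by $\mathbb{N}^n$, and we call a multidegree a \emph{weight}. Let $\eps_1,\dots,\eps_n$ be the standard basis, and put $\eps_I=\sum_{i\in I}\eps_i$ and $\alpha_j=\eps_j-\eps_{j+1}$. The Lie algebra $\mathfrak{gl}_n$ acts on $R$. We use the derivation $f_j$ which replaces $g_j$ by $g_{j+1}$, and the derivation $e_j$ which does the opposite. The simple module of highest weight $\lambda$ is $V_\lambda$.

To the curve $\wo{i_1i_2\dots}$ we attach the function $-\tr(g_{i_1}g^*_{i_2}g_{i_3}g^*_{i_4}\cdots)$, where $g^*$ is the adjugate of $g$. On ${\rm SL}_2^n$, this is the usual identification of the skein algebra at $A=-1$ with the character ring. In particular, distinct multicurves give linearly independent functions~\cite{Bul,PS}. We keep the names $x_{ij}$, $d_I$, $d'_I$, $P_I$ for the corresponding functions, and we set
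\[
z_i=\det g_i,\qquad x_{ii}=-2z_i,\qquad x_{ji}=x_{ij},\qquad y_I=d_I-d'_I=2d_I-P_I.
\]
The function $y_I$ is multilinear and alternating, so it is a non-zero multiple of the determinant of four matrices viewed as vectors.

The group ${\rm SL}_2\times{\rm SL}_2$ acts through ${\rm SO}_4$. By Weyl's fundamental theorems \cite[Chapter~II]{Weyl}, the commutative ring $R$ is generated by the $x_{ij}$ and $y_I$, and its relations are generated by the $5\times5$ minors of $(x_{ij})$ together with
\begin{gather}
\sum_{t=1}^5(-1)^t\,x_{lk_t}\,y_{K\setminus\{k_t\}}\qquad\big(K=\{k_1<\dots<k_5\},\ 1\leq l\leq n\big),\label{eq:W1}\\
y_Iy_J-c\,\det(x_{ij})_{i\in I,\,j\in J}\qquad\big(|I|=|J|=4\big),\label{eq:W2}
\end{gather}
where $c\neq0$ is a constant. Expanding a minor along a row shows that it lies in the ideal generated by~\eqref{eq:W1} and~\eqref{eq:W2}.

Let $F$ be the free product of the polynomial ring $\mathbb{Q}[x_{ij}:i\leq j]$ with the free algebra on the $y_I$, and let $\cJ$ be the kernel of the $\mathfrak{gl}_n$-equivariant surjection $F\to R$. This ideal is generated by the commutators $[x_{ij},y_I]$ and the elements~\eqref{eq:W1}, of total degree $6$, and by the elements~\eqref{eq:W2}, of total degree~$8$.

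\subsection{Filtrations}

Let $\cO$ be the local ring of $\mathbb{Q}[A]$ at $A=-1$. Its maximal ideal is $\hbar\cO$. Let $\sT$ be the free $\cO$-algebra on letters $z_i$, $x_{ij}$ $(i<j)$ and $d_I$, of weights $2\eps_i$, $\eps_i+\eps_j$ and $\eps_I$. We have two morphisms:
\begin{itemize}
\item the evaluation $\ev\colon\sT\to\hn$, which sends each $z_i$ to $1$;
\item the reduction $\sT\to F$, $G\mapsto\overline G$, which sets $A=-1$ and is surjective.
\end{itemize}
Put $H_\mu=\ev(\sT_\mu)$. This is a finitely generated torsion-free $\cO$-module, hence a free one. We write $\nu\preceq\mu$ if $\mu-\nu\in2\mathbb{N}^n$; in this case $H_\nu\subset H_\mu$. Graded and filtered pieces are zero if the weight has a negative entry.

By Lemma~\ref{lem:chords}, the commutator of two letters $x$ evaluates to $\hbar$ times a combination of words of the same weight in the letters $x$ and $z$. Therefore $\ev$ induces a surjection $F_\mu\to H_\mu/\hbar H_\mu$. Its kernels $\cI_\mu$ form an ideal $\cI$ of $F$. An element of $F_\mu$ lies in $\cI$ if and only if it has a lift $G\in\sT_\mu$ with $\ev(G)=0$.

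On the skein side, let $S_\mu$ be the $\cO$-span of the multicurves whose vector of geometric intersection numbers with $\beta_1,\dots,\beta_n$ is $\preceq\mu$. There are finitely many of them. Resolving crossings gives $S_\mu S_\nu\subset S_{\mu+\nu}$, so $\pi(H_\mu)\subset S_\mu$.

\begin{prop}\label{prop:good}
We have $\pi(H_\mu)=S_\mu$, $S_\mu/\hbar S_\mu\cong R_\mu$ and $\cI\subset\cJ$. The map $\pi$ is injective on $H_\mu$ if and only if $\cI_\mu=\cJ_\mu$.
\end{prop}

\begin{proof}
Multiplying the function attached to a multicurve by suitable powers of the $z_i$, we get a map $S_\mu/\hbar S_\mu\to R_\mu$. It is injective by the linear independence recalled above. The composite
\[
F_\mu\longrightarrow H_\mu/\hbar H_\mu\longrightarrow S_\mu/\hbar S_\mu\longrightarrow R_\mu
\]
is the natural surjection, since an element of $R_\mu$ is determined by its values on ${\rm SL}_2^n$. Thus $\cI\subset\cJ$, the last arrow is bijective, and $\pi(H_\mu)=S_\mu$ by Nakayama's lemma. A surjection of free $\cO$-modules of finite rank is injective if and only if it is injective modulo $\hbar$.
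\end{proof}

We call $\mu$ \emph{good} if $\cI_\mu=\cJ_\mu$. If $\mu$ is good and $\nu\preceq\mu$, then $\nu$ is good. Weights of total degree less than $6$ are good, since $\cJ$ vanishes there.

\section{Transport of the relations}\label{sec:transport}

\subsection{Polarisation}

The ideal $\cI$ has no obvious reason to be stable under $\mathfrak{gl}_n$. The next lemma gives what we need.

\begin{lemm}\label{lem:transport}
If $\nu$ and $\nu+\alpha_j$ are good, then $f_j(\cJ_\nu)\subset\cI$.
\end{lemm}

\begin{proof}
For $G\in\sT$ of weight $\mu$, put $\chi(G)=q^{\mu_j-\mu_{j+1}}$. We define two $\cO$-linear operators $D^\pm$ on $\sT$, shifting weights by $\pm\alpha_j$, by the rule $D^\pm(GG')=D^\pm(G)G'+\chi(G)\,G\,D^\pm(G')$ and the following values. Here $I$ and $I^+$ are as in Lemma~\ref{lem:move}(2), $K$ contains $j$ and $j+1$, $K^\circ=K\setminus\{j,j+1\}$, and $u_\varnothing=-2$:
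\[
\begin{array}{c|ccccc}
 & u_I & u_{I^+} & u_K & z_j & z_{j+1}\\ \hline
D^+ & 0 & A^{-1}u_I & -z_ju_{K^\circ} & 0 & q^{-1}x_j\\
D^- & -Au_{I^+} & 0 & z_{j+1}u_{K^\circ} & -qx_j & 0
\end{array}
\]
The remaining letters are sent to $0$. For every homogeneous $G$, we claim that
\begin{gather}
\hbar^{-1}\big(x_j\ev(G)-\chi(G)\ev(G)x_j\big)=\ev(D^+G)+\ev(D^-G),\label{eq:D1}\\
\overline{D^+G}=-e_j\overline G,\qquad \overline{D^-G}=f_j\overline G.\label{eq:D2}
\end{gather}
In each identity both sides obey the same Leibniz rule, so it is enough to take a letter for $G$. Then~\eqref{eq:D1} is Lemma~\ref{lem:move}, and is immediate for the letters $z_i$. The identities~\eqref{eq:D2} can be checked in $R$, because $F\to R$ is injective in total degree at most $4$. There they follow from the trace formula and $gg^*=\det g$.

Take an element of $\cJ_\nu=\cI_\nu$, and lift it to $G$ with $\ev(G)=0$. By~\eqref{eq:D1}, the element
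\[
h=\ev(D^+G)=-\ev(D^-G)
\]
lies in both $H_{\nu+\alpha_j}$ and $H_{\nu-\alpha_j}$. Using the basis of multicurves, we find
\[
\pi(h)\in S_{\nu+\alpha_j}\cap S_{\nu-\alpha_j}=S_{\nu'},\qquad \nu'=\nu-\eps_j-\eps_{j+1}.
\]
The class of $\pi(h)$ in $R_{\nu+\alpha_j}$ is the image of $-e_j\overline G$, which vanishes because $\cJ$ is stable under $e_j$. So the coefficients of $\pi(h)$ are divisible by $\hbar$, and $\pi(h)=\hbar\,\pi(h')$ for some $h'\in H_{\nu'}$. Both $h$ and $h'$ lie in $H_{\nu+\alpha_j}$, where $\pi$ is injective. Hence $h=\hbar h'\in\hbar H_{\nu-\alpha_j}$. By~\eqref{eq:D2}, this says that $f_j\overline G\in\cI$.
\end{proof}

For a fixed total degree, we argue by induction on the \emph{height} $\sum_i i\mu_i$. If all weights of smaller height than $\mu$ are good, the lemma gives
\begin{equation}\label{eq:lower}
\sum_j f_j(\cJ_{\mu+\alpha_j})\subset\cI_\mu .
\end{equation}
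The codimension of the left-hand side in $\cJ_\mu$ is the multiplicity of $V_\mu$ in $\cJ$. So only the highest weights of $\cJ$ require an argument.

\subsection{Relations of degree six}

\begin{lemm}\label{lem:six}
All weights of total degree $6$ are good.
\end{lemm}

\begin{proof}
In this degree, $\cJ$ is the direct sum of the span $C$ of the commutators $[x_{ij},y_I]$ and the span of the elements~\eqref{eq:W1}. The latter is isomorphic to $V_{(2,1^4)}$, and
\[
C\cong {\rm Sym}^2\otimes\Lambda^4=V_{(3,1^3)}\oplus V_{(2,1^4)}.
\]
The weight space $\cJ_{(3,1^3)}$ is spanned by $[z_1,y_{1234}]$, which lies in $\cI$. In weight $(2,1^4)$ we need two elements of $\cI$ which are independent modulo $V_{(3,1^3)}$.

The first one is $[x_{12},y_{1345}]$, which lies in $\cI$ by~\eqref{eq:move}. It is not killed by the equivariant map ${\rm Sym}^2\otimes\Lambda^4\to\mathbb{Q}^n\otimes\Lambda^5$, $ab\otimes\omega\mapsto a\otimes(b\wedge\omega)+b\otimes(a\wedge\omega)$, so it does not belong to $V_{(3,1^3)}$.

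For the second one, we apply~\eqref{eq:rmove} four times and rewrite~\eqref{R1} as
\[
A^{-1}\big(x_{15}d_{1234}-q^{-1}x_{14}d_{1235}+q^{-2}x_{13}d_{1245}-q^{-3}x_{12}d_{1345}\big)+\big(1+q^{-4}\big)d_{2345}-P_{2345}=0.
\]
Multiplying the last two terms by $z_1$, we get an element of $\sT_{(2,1^4)}$ whose reduction lies in $\cI$. This reduction remains non-zero when the letters are made to commute, so it does not belong to $C$.
\end{proof}

\subsection{Relations of degree eight}

\begin{lemm}\label{lem:eight}
All weights of total degree $8$ are good.
\end{lemm}

\begin{proof}
Let $\cJ_6$ and $\cJ_8$ be the parts of $\cJ$ of total degree $6$ and $8$, and let $F'\subset F$ be spanned by the words with at most one letter $y$. The space $\cJ_8\cap F'$ is spanned by the products of $\cJ_6$ with the $x_{ij}$, so it lies in $\cI$ by Lemma~\ref{lem:six}. Keeping only the terms in $y_Iy_J$, which we call the \emph{quadratic part}, we get
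\[
\cJ_8/(\cJ_8\cap F')\cong\Lambda^4\otimes\Lambda^4=\bigoplus_{p=0}^{4}V_{\lambda_p},\qquad \lambda_p=\big(2^{4-p},1^{2p}\big),
\]
where the summands with more than $n$ parts are absent. Let $L=\{1,\dots,4-p\}$. The highest weight vector of $V_{\lambda_p}$ is $\sum{\rm sgn}(M,M')\,y_{L\cup M}\,y_{L\cup M'}$, summed over the ordered partitions of $\{5-p,\dots,4+p\}$ into two sets of size $p$. When the monomials are declared orthonormal, $e_j$ and $f_j$ are adjoint, so this vector is orthogonal to the images of the $f_j$. In view of~\eqref{eq:lower}, the induction goes through at $\lambda_p$ as soon as $\cI$ contains an element whose quadratic part is not orthogonal to this vector. A single product $y_Iy_J$ has this property, and so does a commutator $[y_I,y_J]$ if $p$ is odd.

\smallskip\noindent{\bf Denominators.} For $\mu$ of total degree $8$, let $H'_\mu\subset H_\mu$ be spanned over $\cO$ by the words with at most one letter $d$. As in Section~\ref{sec:limit}, we have a surjection $F'_\mu\to H'_\mu/\hbar H'_\mu$. By Lemma~\ref{lem:six} it kills $\cJ_8\cap F'_\mu$, since a word of total degree $6$ has at most one letter $d$. Also $F'_\mu\to R_\mu$ is surjective, by~\eqref{eq:W2}. Hence $H'_\mu/\hbar H'_\mu\cong R_\mu$, and $\pi\colon H'_\mu\to S_\mu$ is an isomorphism.

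Now suppose that $\ev(Q)=G$ in $\hn$, with $Q\in\sT_\mu$ and $G\in\Bbbk H'_\mu$. Since $\pi(G)\in S_\mu$, we have in fact $G\in H'_\mu$. It follows that $\cI_\mu$ contains an element with the same quadratic part as $\overline Q$.

\smallskip\noindent{\bf The cases $p\leq3$.} We apply this to four relations. For $p=1$ we use the $q$-Serre relation $A\,d_{1235}d_{1234}-A^{-1}d_{1234}d_{1235}=\hbar x_{45}$. For $p=0,2,3$ we use \eqref{R2}, \eqref{R3} and $\hbar$ times~\eqref{R4}. Each right-hand side is a $\Bbbk$-combination of words of weight $\preceq\lambda_p$ in the letters $x$. As $d_I$ and $d'_I$ reduce to $\frac12(P_I\pm y_I)$, the quadratic parts of the left-hand sides are non-zero multiples of
\[
\begin{array}{c|cccc}
p&0&1&2&3\\ \hline
 & y_{1234}^2 & [y_{1235},y_{1234}] & y_{1256}\,y_{1234} & [y_{1567},y_{1234}]
\end{array}
\]
as required.

\smallskip\noindent{\bf The case $p=4$.} No new relation is needed for $\lambda_4=(1^8)$. Since $\lambda_4\preceq\nu=(3,1^7)$, it is enough to show that $\nu$ is good. Modulo $\cI$, the $x_{ij}$ are central and the elements~\eqref{eq:W1} vanish. So do the elements~\eqref{eq:W2} with $I,J\subset\{1,\dots,8\}$ and $I\cap J=\{1\}$, because their weights have smaller height than $\lambda_4$. Thus $\cJ_\nu$ is spanned modulo $\cI$ by the products of $x_{11}$ with the elements~\eqref{eq:W2} for which $I\sqcup J=\{1,\dots,8\}$.

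Say that $1\in J$; the other case is symmetric. By~\eqref{eq:W1} with $l=1$ and $K=I\cup\{1\}$, we can replace $x_{11}y_I$ by a combination of terms $x_{1i}y_{I'}$ with $1\in I'$. Each $y_{I'}y_J$ is then congruent to a polynomial in the $x_{ij}$. Our element is therefore congruent to a polynomial in the $x_{ij}$ which has weight $\nu$ and lies in $\cJ$. The relations among the $x_{ij}$ are generated by the $5\times5$ minors~\cite{Weyl}, whose weights have total degree $10$ and entries at most $2$. As $\nu$ has total degree $10$ and $\nu_1=3$, this polynomial is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Lemmas~\ref{lem:six} and~\ref{lem:eight}, the ideal $\cI$ contains the generators of $\cJ$. Hence all weights are good, and $\pi\colon H_\mu\to S_\mu$ is bijective for all $\mu$. The $H_\mu$ span $\hn$ and the $S_\mu$ span $\cS(\Sigma_n)$. The weights in one class modulo $2$ form a directed set for $\preceq$, and different classes involve disjoint sets of multicurves. So $\pi$ is bijective.
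\end{proof}

\section{Consequences}\label{sec:cons}

\subsection{Closed surfaces}

Let $n=2g+1$, and let $\widehat\Sigma$ be the closed surface obtained by capping the boundary curve $\partial$ of $\Sigma_n$. Put $c_1=c'_1=x_1$ and, for $1\leq m<g$ and $J=\{2m,2m+1,2m+2,2m+3\}$,
\[
c_{m+1}=r_{2m+2}r_{2m+1}r_{2m}\big([c_m,d_J]_A\big),\qquad c'_{m+1}=r_{2m+2}r_{2m+1}r_{2m}\big([c'_m,d'_J]_A\big).
\]
By Appendix~\ref{app}, $\pi(c_m)=\wo{1,2,\dots,2m}$ and $\pi(c'_m)=\wo{1,2,\dots,2m}'$.

\begin{theo}\label{th:closed}
For $g\geq2$, the skein algebra of the closed surface of genus $g$ is the quotient of $\mathfrak{h}(2g+1)$ by the relation
\begin{equation}
c_g=c'_g.\tag{R5}\label{R5}
\end{equation}
\end{theo}

\begin{proof}
We identify $\hn$ with $\cS(\Sigma_n)$, and write $\equiv$ for congruence modulo the ideal generated by $c_g-c'_g$. Call two curves \emph{twins} if they bound a pair of pants together with $\partial$. The curves $c_g$ and $c'_g$ are non-separating twins, so~\eqref{R5} holds in $\cS(\widehat\Sigma)$.

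Both curves meet $x_{2g}$ once and miss the other Humphries curves. Hence a Humphries twist or its inverse sends $c_g-c'_g$ to itself or to a $q$-commutator with $x_{2g}$. These twists generate the mapping class group~\cite{FM}, so the ideal is invariant. By the classification of surfaces, any two non-separating twins are congruent.

Let $\gamma$, $\gamma'$ be twins which are essential in $\widehat\Sigma$. Their pair of pants lies in a four-holed sphere with boundary curves $\partial,\gamma,\gamma_1,\gamma_2$, where $\gamma_1$ and $\gamma_2$ are non-separating. In this sphere, choose twins $\gamma'_1$, $\gamma'_2$ of $\gamma_1$, $\gamma_2$ which meet each other twice and have $\gamma'$ as a smoothing. Up to exchanging the indices, there is a curve $\gamma''$ such that
\[
\gamma'_1\gamma'_2=q\gamma'+q^{-1}\gamma''+\gamma_1\gamma_2+\partial\gamma,\qquad
\gamma'_2\gamma'_1=q^{-1}\gamma'+q\gamma''+\gamma_1\gamma_2+\partial\gamma.
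\]
Both left-hand sides are congruent to $\gamma_1\gamma_2$. Eliminating $\gamma''$, we get
\begin{equation}\label{eq:twin}
\kappa\gamma'+\partial\gamma\equiv0.
\end{equation}
In particular $(\partial+\kappa)\gamma\equiv0$ for every non-separating curve $\gamma$. Such curves generate the unit ideal: the constant term of~\eqref{R2} is $-\kappa^2$, and every other term contains one of them. As $\partial$ is central, we obtain $\partial\equiv-\kappa$. Then~\eqref{eq:twin} gives $\gamma'\equiv\gamma$ for separating twins too.

An isotopy in $\widehat\Sigma$ is a sequence of isotopies in $\Sigma_n$ and of replacements of a curve by a twin. Therefore the quotient is spanned by one element for each multicurve of $\widehat\Sigma$. These elements are sent to a basis of $\cS(\widehat\Sigma)$.
\end{proof}

Santharoubane's algebra $\mathcal{A}$ for the Humphries curves depends on a presentation of the mapping class group modulo its centre. For every choice there are surjections from $\cB_n$ to $\mathcal{A}$ and from $\mathcal{A}$ to the skein algebra \cite[Sections~1 and~3]{San}. We can therefore say what is missing from his conjecture.

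\begin{coro}
For a surface of genus $g\geq2$ with one boundary component, the kernel of the map from $\mathcal{A}$ to the skein algebra is generated by \eqref{R1}--\eqref{R4}. For a closed surface, it is generated by \eqref{R1}--\eqref{R5}.
\end{coro}

\subsection{A central element for the Nelson--Regge algebra}

\begin{theo}\label{th:NR}
There is a central element $\Omega$ of $U'_q(\mathfrak{so}_5)$, reducing to $\det(x_{ij})_{1\leq i,j\leq5}$ at $A=-1$, with the following property. For all $n\geq5$, the map $\pi$ induces an isomorphism from $U'_q(\mathfrak{so}_n)/(\Omega)$ onto the subalgebra of $\cS(\Sigma_n)$ fixed by $\iota$.
\end{theo}

\begin{proof}
We repeat Section~\ref{sec:limit} and Lemma~\ref{lem:transport} for $U_n$, or for any quotient through which $\pi$ factors, using no letter $d$. The modules $S_\mu$ and $R_\mu$ are replaced by their $\iota$-invariant parts. Since $\iota$ fixes the $x_{ij}$ and changes the sign of the $y_I$, the ring $R^\iota$ is generated by the $x_{ij}$. The ideal $\cJ$ is now generated by the $5\times5$ minors, which span a simple module $V_{(2^5)}$. The proofs are unchanged.

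First take $n=5$ and $\nu=(2^5)$, and lift the determinant to $G\in\sT_\nu$. Then $\pi(\ev G)\in\hbar S_\nu^\iota=\hbar\,\pi(H_\nu)$. Changing $G$ by a multiple of $\hbar$, we may assume that $\Omega=\ev(G)$ lies in the kernel of $\pi$. In $U_n/(\Omega)$ the weight $\nu$ is then good. By~\eqref{eq:lower} so are all weights of total degree $10$, and we conclude as for Theorem~\ref{th:main}.

For the centrality, we work in $U_5$. There the weights $\nu\pm\alpha_j$ are good, because $\cJ$ vanishes in these weights. By~\eqref{eq:D1}, we have $[x_j,\Omega]=\hbar(h^++h^-)$ with $h^\pm\in H_{\nu\pm\alpha_j}$. Now $\pi(h^+)=-\pi(h^-)$ lies in $S^\iota_{\nu-\eps_j-\eps_{j+1}}$, so it equals $\pi(h')$ for some $h'\in H_{\nu-\eps_j-\eps_{j+1}}$. By injectivity in the two weights, $h^+=h'=-h^-$.
\end{proof}

\appendix
\section{Details for some proofs}\label{app}

All computations below use~\eqref{eq:cross}, and we omit $\pi$ from the notation.

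\subsection{The elements $P_I$ and $W_I$}

We write $M|M'$ for the diagram with chords $M$ in the first disc and $M'$ in the second. Only the order of the indices matters, so we take $I=\{1,2,\dots\}$. With $M=(12)(34)$ and $M'=(14)(23)$, we have
\[
x_{13}x_{24}=\big(A^{-1}M+AM'\big)\big|\big(A^{-1}M+AM'\big)=q^{-1}x_{12}x_{34}+q\,x_{14}x_{23}+\wo{1234}+\wo{1234}'.
\]
This gives $P_I=\wo{I}+\wo{I}'$, hence $d'_I=\wo{I}'$. For six points, put
\begin{gather*}
M_1=(12)(34)(56),\qquad M_2=(16)(23)(45),\\
N_1=(14)(23)(56),\qquad N_2=(12)(36)(45),\qquad N_3=(16)(25)(34).
\end{gather*}
Then
\begin{align*}
x_{12}d_{3456}&=M_1|N_2,\\
x_{13}d_{2456}&=\big(A^{-1}M_1+AN_1\big)\big|\big(A^{-1}N_2+AM_2\big),\\
x_{14}d_{2356}&=N_1\big|\big(q^{-1}N_2+M_1+M_2+qN_3\big),\\
x_{15}d_{2346}&=\big(A^{-1}N_1+AM_2\big)\big|\big(A^{-1}M_1+AN_3\big),\\
x_{16}d_{2345}&=M_2|N_3.
\end{align*}
The sum of these lines with coefficients $q^{-2},-q^{-1},1,-q,q^2$ is $-q^{-1}M_1|M_2-q\,M_2|M_1$. Adding the image of this identity by $\iota$, we get $W_I=M_1|M_2+M_2|M_1=\wo{I}+\wo{I}'$.

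\subsection{The defining relations}

When two curves cross the same arc, we put a dot on the points of the lower curve. We give the order of these points in the first disc; it is reversed on each arc in the second disc.

\smallskip\noindent{\bf Relation \eqref{R1}.} By~\eqref{eq:artin}, the twists $t_4,t_3,t_2,t_1$ send $\wo{1234}$ successively to $\wo{123454}$, $\wo{123453}$, $\wo{123452}$ and $\wo{123451}=\wo{2345}'$.

\smallskip\noindent{\bf Relation \eqref{R2}.} We have $[x_{23},[x_{12},x_{14}]_A]_A=r_2r_1(x_{14})$, because $x_{23}$ commutes with $x_{14}$. By~\eqref{eq:artin}, this is the curve $\wo{123214}=\wo{321412}$. Place $x_{34}$ over it, with the order $\dot3<3<4<\dot4$. There are two crossings, both in the second disc, where $(34)$ passes over $(\dot2\dot3)$ and $(\dot1\dot4)$. The four smoothings give
\[
x_{34}\wo{321412}=q\wo{123123}+q^{-1}\wo{124124}+x_{12}^2+d_{1234}d'_{1234}.
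\]

\smallskip\noindent{\bf Relation \eqref{R3}.} Place $d_{1234}$ over $d_{1256}$, with the order $1<\dot1<2<\dot2$. The chord $(12)$ crosses $(\dot1\dot2)$ in the first disc, and $(14)$ crosses $(\dot25)$ in the second. We find
\[
d_{1234}d_{1256}=q^{-1}d_{3456}+q\,\widetilde d+x_{34}x_{56}+x_{12}\wo{123456}
\]
for a certain curve $\widetilde d$. The opposite product has $q$ and $q^{-1}$ exchanged, so
\[
\hbar^{-1}\big(q\,d_{1256}d_{1234}-q^{-1}d_{1234}d_{1256}\big)=\kappa\,d_{3456}+x_{34}x_{56}+x_{12}\wo{123456}.
\]
On the other hand, $d_{1234}$ and $d'_{1256}$ are disjoint, as we see with the order $\dot1<1<2<\dot2$. Thus
\[
\hbar^{-1}\big(q\,d'_{1256}d_{1234}-q^{-1}d_{1234}d'_{1256}\big)=d'_{1256}d_{1234}.
\]
The sum of the last two identities and of their images by $\iota$ is~\eqref{R3}.

\smallskip\noindent{\bf Relation \eqref{R4}.} Place $d'_{1567}$ over $d_{1234}$, with the order $1<\dot1$. The only crossing is in the second disc, where $(15)$ passes over $(\dot14)$. Its smoothing with coefficient $A$ is $(\dot11)(45)$, so $[d'_{1567},d_{1234}]_A=\wo{234567}'$. We add the image by $\iota$.

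\subsection{The curves $c_m$}

Assume that $c_m=\wo{1,\dots,2m}$, and put $k=2m$. Place $c_m$ over $d_J$, with the order $k<\dot k$. The only crossing is in the second disc, where $(1,k)$ passes over $(\dot k,k+3)$. Hence
\[
[c_m,d_J]_A=\wo{1,\dots,k-1,k+1,k+2,k+3}.
\]
By~\eqref{eq:artin}, $t_{k+2}t_{k+1}t_k$ sends this curve to $\wo{1,\dots,k+2}$. The formula for $c'_m$ follows by applying $\iota$, which commutes with the $t_j$.

\end{document}
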